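\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{M}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Entire functions with infinitely many singular values]
{Thurston's theorem for entire functions with infinitely many singular values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Strien recently characterized the post-singularly finite entire
functions by the absence of Levy cycles. We prove that the same
criterion characterizes all sub-hyperbolic entire functions, whose
singular sets may be uncountable. We also obtain it for a class of
maps with a Baker domain and an unbounded singular set.
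\end{abstract}

\maketitle

\section{Introduction}

A \emph{topological entire map} is a composition $f=G\circ w$ of a
transcendental entire function $G$ and a homeomorphism $w$ of $\C$.
All homeomorphisms in this paper preserve the orientation. The
\emph{singular set} $S(f)$ is the smallest closed subset of $\C$ over
whose complement $f$ is a covering. The realization problem asks when
the dynamics of $f$ is, up to isotopy, that of an entire function.

In finite degree, Thurston solved this problem for post-critically
finite maps \cite{DH}, and for polynomials his obstructions reduce to
Levy cycles \cite{BFH}. Cui, Jiang and Sullivan allowed critical orbits
converging to attracting cycles; proofs are given in \cite{CT} and
\cite{ZJ}. In infinite degree, the first result was that of Hubbard,
Schleicher and Shishikura on exponential maps \cite{HSS}. Escaping
singular orbits were studied by Bogdanov \cite{Bo}. After partial
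results of Shemyakov and Prochorov, van Strien \cite{vS} settled the
post-singularly finite case.

In all of these works $S(f)$ is finite. The natural class for
hyperbolic entire dynamics, however, is the Eremenko--Lyubich class
$\mathcal B$ of functions with bounded singular set \cite{EL}. Here we
solve the realization problem for sub-hyperbolic maps in the whole of
$\mathcal B$.

\begin{definition}
A \emph{sub-hyperbolic model} is a topological entire map $f$ together
with a non-empty union $D$ of finitely many smooth Jordan disks with
disjoint closures, and a finite set $P\subset\C\setminus\overline D$,
such that $f$ is holomorphic near $\overline D$ and
$$
f(\overline D)\subset D,\qquad f(P)\subset D\cup P,\qquad
S(f)\subset D\cup P .
$$
We write $Q=\overline D\cup P$.
\end{definition}

Nothing is assumed about the compact set $S(f)\cap D$, the local
degrees, the asymptotic values or the growth of $G$. Every
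sub-hyperbolic entire function in the sense of \cite{MB} is such a
model: take a large hyperbolic disk in each Fatou component which meets
the post-singular set.

\begin{definition}\label{def}
A simple closed curve $\gamma\subset\C\setminus Q$ surrounding at least
two points of $Q$ is a \emph{Levy curve} if, for some $n\ge1$, a
component of $f^{-n}(\gamma)$ is a closed curve which is isotopic to
$\gamma$ in $\C\setminus Q$ and is mapped onto $\gamma$ with degree one.

An entire function $g$ \emph{realizes} $f$ if $\phi f=g\psi$ for two
homeomorphisms $\phi,\psi$ of $\C$ which are isotopic rel $Q$ and
conformal in the interior of $Q$.
\end{definition}

\begin{M}
A sub-hyperbolic model is realized by an entire function if and only if
it has no Levy curve. The realization is unique up to affine
conjugation.
\end{M}

As an application, attracting cycles can be prescribed in every
quasiconformal equivalence class in $\mathcal B$.

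\begin{corollary}\label{cor}
Let $G\in\mathcal B$. Let $D_1,\dots,D_n$ be smooth Jordan disks with
disjoint closures which cover $S(G)$ and each meet $S(G)$, and let
$p_1,\dots,p_n\ge1$. Then there are quasiconformal maps $\phi,\psi$ such
that $\phi G\psi^{-1}$ is entire and has exactly $n$ attracting cycles,
the $j$-th of which has period $p_j$ and attracts $\phi(D_j)$.
\end{corollary}

Our second theorem goes outside $\mathcal B$. Let $H=\{\re z\ge0\}$ and
$L=\{\re z<1\}$.

\begin{definition}
A \emph{Baker model} is a quasiregular topological entire map $f$
together with a finite set $P\subset\C\setminus H$ such that
\begin{itemize}
\item[(B1)] $f$ is holomorphic near $H$, and $\re f(z)\ge\re z+1$ on $H$;
\item[(B2)] $f(P)\subset P\cup H$ and $S(f)\cap L\subset P$;
\item[(B3)] the components of $f^{-1}(L)$ are mapped properly onto $L$,
all but finitely many with degree one, and in each of them
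$f(z)/z\to\infty$ as $z\to\infty$;
\item[(B4)] $\chi^{-1}f$ is holomorphic outside a compact set, for some
quasiconformal $\chi$ equal to the identity outside a compact set.
\end{itemize}
Definition~\ref{def} applies with $Q=H\cup P$.
\end{definition}

For instance, $G(z)=z+5+e^{-z-1}$ has the critical values $5+2\pi ik$.
Let $\chi$ drag finitely many of them horizontally out of $H$. Then
$\chi Gw$ is a Baker model for every quasiconformal $w$, compactly
supported in $\C\setminus H$, for which each of their orbits is finite
or enters $H$.

\begin{theorem}\label{baker}
A Baker model is realized by an entire function if and only if it has
no Levy curve. The realization has a Baker domain containing $\phi(H)$.
\end{theorem}

\begin{remark}
We do not claim uniqueness in Theorem~\ref{baker}, and we do not treat
general unbounded singular sets. The Main Theorem uses the theorem of
the preprint \cite{vS}, which is stated in \S4.
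\end{remark}

The difficulty caused by an infinite singular set lies in the
components of $f^{-1}(D)$. One cannot in general replace $f$ on them by
a map with finitely many singular values while keeping the dilatation
bounded: Bishop \cite{Bi} showed that some tracts in class $\mathcal B$
do not occur in finite type, even up to quasiconformal maps. Nor can one
simply collapse each disk of $D$ to a point, since this can disconnect
the covering surface and gives no control of its conformal type. We
therefore give up the bound on the dilatation and keep only the
conformal type. We close up the components along trees adapted to a
sequence of functions of small Dirichlet energy. This gives a map of
finite type whose surface is still the plane. Parabolicity then allows
us to restore the original map far from the origin as a small
perturbation.

In \S2 we prove necessity and uniqueness, and normalize the model. In
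\S3 we prove the Filling Lemma. In \S4 we use it to build a
post-singularly finite map without Levy cycles. In \S5 we pass from the
realization of this map to that of $f$, which proves the Main Theorem.
Theorem~\ref{baker} is proved in \S6.

\section{The pull-back operator}

We use two standard facts about a topological entire map $f$. First,
isotopies relative to a closed set containing $S(f)$ lift under $f$.
Second, by the argument principle, the components of the preimage of a
Jordan disk are simply connected, and if $f$ is injective on a Jordan
curve then it maps the inside homeomorphically onto the inside of the
image.

\begin{lemma}\label{nec}
A realized sub-hyperbolic model or Baker model has no Levy curve.
\end{lemma}

\begin{proof}
Let $g$ be a realization and $\Omega=\C\setminus\phi(Q)$. If $Q$ is
bounded, a curve surrounding all of $\phi(Q)$ has no closed lift, since
$g$ is transcendental. So a Levy curve would give a closed geodesic of
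$\Omega$. The map $g^n:g^{-n}(\Omega)\to\Omega$ is a covering and
$g^{-n}(\Omega)\subsetneq\Omega$. A lift of degree one of this geodesic
is therefore strictly shorter in $\Omega$, and cannot be homotopic to it.
\end{proof}

Until \S6, $f=Gw$ is a sub-hyperbolic model. Since $w$ is conformal near
$\overline D$, it is isotopic rel $Q$ to a quasiconformal map which
agrees with it there. So we may assume that $f$ is quasiregular.

Let $T$ be the set of quasiconformal homeomorphisms $\phi$ of $\C$ which
are conformal on $D$, modulo affine maps and isotopy rel $Q$. This is
the Teichm\"uller space of $\C\setminus Q$ relative to its boundary; let
$d$ be its metric. Define $\sigma[\phi]=[\psi]$, where $\phi f\psi^{-1}$
is entire. In any realization, $\psi$ is conformal near $\overline D$,
so that $\phi$ and $\psi$ can be made quasiconformal by an isotopy and
its lift. Thus $f$ is realized exactly when $\sigma$ has a fixed point,
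and the fixed point determines the realization up to affine conjugation.

The next proof is the shielding ring argument of Zhang and Jiang
\cite{ZJ}.

\begin{lemma}\label{contr}
We have $d(\sigma x,\sigma x')<d(x,x')$ for $x\ne x'$. Hence $f$ has at
most one realization, and $f$ is realized if some iterate $f^m$ is.
\end{lemma}

\begin{proof}
Choose representatives $\phi,\phi'$ with $\phi'\phi^{-1}$ extremal, and
let $\psi,\psi'$ be their lifts. Then $\psi'\psi^{-1}$ has the same
maximal dilatation. Its Beltrami coefficient $\mu$ vanishes on thin
rings attached to the disks of $\psi(D)$. If $\psi'\psi^{-1}$ were
extremal, the Hamilton--Krushkal condition \cite{Ga} would give
holomorphic quadratic differentials $q_n$ of norm one on
$\C\setminus\psi(Q)$ with $\int\mu q_n\to\|\mu\|_\infty>0$. Their mass in
the rings tends to zero, so $q_n\to0$ uniformly on the core curves of
the rings. Take $c\in\psi(D)$ and
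$$
r(z)=(z-c)^3\prod_{p\in\psi(P)}\frac{z-p}{z-c}.
$$
Outside the core curves, $rq_n$ is holomorphic, also at $\infty$, and
$1/r$ is integrable. By the maximum principle $\|q_n\|\to0$, a
contradiction.

Finally, if $x$ is fixed by $\sigma^m$, then so is $\sigma x$, and
therefore $\sigma x=x$.
\end{proof}

We need the following form of Shishikura's surgery principle \cite{Sh}.

\begin{lemma}\label{surg}
Let $F:\C\to\C$ be quasiregular, and holomorphic on an open set $O$. Let
$E\supset O$ be closed, with $F(E)\subset O$. Suppose that $\phi,\psi$
are quasiconformal, that $\phi=\psi$ on $E$, and that
$g=\phi F\psi^{-1}$ is holomorphic outside $g^{-1}(\phi(E))$. Then there
is a quasiconformal $h$ such that $hgh^{-1}$ is entire and $h\phi$ is
conformal on $O$.
\end{lemma}

\begin{proof}
Transport the standard structure of $O$ to $\phi(O)$. It is
$g$-invariant. Pull it back by the iterates of $g$, and use the standard
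structure elsewhere. An orbit meets $g^{-1}(\phi(E))$ at most twice
before entering $\phi(O)$. So this invariant structure has bounded
dilatation, and we let $h$ integrate it.
\end{proof}

\begin{lemma}\label{norm}
Suppose that $f$ has no Levy curve. Let $P^*$ be the set of points of
$P$ which never enter $D$. There are an iterate $F=f^m$, a union
$\Delta$ of smooth Jordan disks $\Delta_1,\dots,\Delta_J$ with disjoint
closures, and a self-map $s=s\circ s$ of $\{1,\dots,J\}$ such that
\begin{enumerate}
\item $Q\setminus P^*\subset\Delta$ and
$F(\overline\Delta_j)\subset D\cap\Delta_{s(j)}$;
\item the component $U_j$ of $F^{-1}(\Delta)$ containing
$\overline\Delta_j$ contains no other $\Delta_i$;
\item if $s(j)=j$, then $F$ is not injective on $U_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D^0$ be the union of the periodic disks of $D$. The sets
$f^{-n}(D^0)$ increase, and contain $Q\setminus P^*$ for large $n$.
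Their components partition the finitely many components of
$Q\setminus P^*$ into classes. Choose a multiple $m$ of all the periods
such that this partition is the same for all $n\ge m$. For each class,
choose a disk $\Delta_j$ which contains it and is compactly contained in
the corresponding component of $f^{-m}(D^0)$. This gives (1) and the map
$s$. Since $U_j\subset f^{-2m}(D^0)$, we get (2).

As $S(F)\subset Q$, the map $F$ is a covering over a neighborhood of
$\partial\Delta$. If $s(j)=j$ and $F|U_j$ is injective, then
$\partial U_j$ is a closed curve mapped onto $\partial\Delta_j$ with
degree one. By (2) the two curves are isotopic in $\C\setminus Q$, so
$\partial\Delta_j$ is a Levy curve. This proves (3).
\end{proof}

We call $j$ \emph{fixed} if $s(j)=j$.

\section{Filling Lemma}

We begin with a statement about chord diagrams.

\begin{lemma}\label{chord}
Let $2m$ points divide the boundary of a disk into arcs
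$I_0,\dots,I_{2m}=I_0$, and attach a real number $u_i$ to $I_i$. Then
the points can be joined in pairs by disjoint chords so that each
complementary region $X$ is adjacent to at most four arcs and
$$
\sum_X(\operatorname{osc}_Xu)^2\le300\sum_{i=0}^{2m-1}|u_{i+1}-u_i|^2 .
$$
Here $\operatorname{osc}_Xu$ is the oscillation of $u_i$ over the arcs
adjacent to $X$.
\end{lemma}

\begin{proof}
We describe a recursive step, applied to a pair $p<q$ of the same
parity and starting from $(0,2m)$. Choose $r$ of this parity, with
$p\le r<q$, such that $(u_p+u_q)/2$ lies between $u_r$ and $u_{r+2}$.
Join the two ends of $I_{r+1}$. If $p<r$, join the last point of $I_p$
to the first point of $I_r$, and continue with $(p+1,r-1)$. If $r+2<q$,
join the last point of $I_{r+2}$ to the first point of $I_q$, and
continue with $(r+3,q-1)$. A pair of equal indices ends the recursion.

Let $x=|u_q-u_p|$, and let $y$ be the sum of the absolute values of the
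jumps of $u$ at the at most six points joined in this step. The step
produces one region adjacent to $I_p,I_r,I_{r+2},I_q$, with oscillation
at most $x+y$. Regions not produced in this way are adjacent to a single
arc. Each of the two new pairs has $x'\le x/2+y$, and
$$
2(x/2+y)^2\le\tfrac34x^2+6y^2 .
$$
The first step has $x=0$. Summing over all steps gives
$\sum x^2\le24\sum y^2$, and so $\sum(x+y)^2\le50\sum y^2$. Each point is
joined only once, so $\sum y^2\le6\sum|u_{i+1}-u_i|^2$.
\end{proof}

From now on write $F=Gw$, with $G$ entire and $w$ quasiconformal. The
components of $G^{-1}(\Delta)$ are called \emph{holes}. Divide each
$\Delta_j$ into two halves by a smooth crosscut transverse to the
boundary. Choose a point $a_j$ in one half, a point $b_j$ in the other,
and an arc $e_j\subset\Delta_j$ from $a_j$ to $b_j$ which meets the
crosscut once.

Closing up a surface along trees is familiar from Bishop's folding
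\cite{Bi}, and deciding its type by a discrete energy from Doyle's
criterion \cite{Do}. In the next lemma the trees are chosen to fit the
test functions.

\begin{lemma}[Filling Lemma]\label{fill}
There is a locally quasiregular map $G^\flat:\C\to\C$ such that
\begin{enumerate}
\item $G^\flat=G$ outside the holes, and
$(G^\flat)^{-1}(\Delta_j)=G^{-1}(\Delta_j)$ for all $j$;
\item $S(G^\flat)\subset S_0:=P^*\cup\{a_j,b_j:1\le j\le J\}$;
\item the hole $w(U_j)$ contains a $G^\flat$-lift of $e_{s(j)}$ whose end
over $b_{s(j)}$ is not critical and, if $j$ is fixed, whose end over
$a_j$ is critical;
\item $G^\flat$ is a topological entire map.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundaries of the holes form a locally finite family of smooth
curves covering $\partial\Delta$. Call the preimages of the two ends of
a crosscut \emph{vertices}; they are of two kinds, which alternate along
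each curve. They divide the curves into $a$-\emph{sides} and
$b$-\emph{sides}, named after the half which the image bounds. Take thin
disjoint closed collars outside the $\Delta_j$, free of singular values,
and cut each into two rectangles at the ends of the crosscut. Each side
then bounds a lift of a rectangle, which we call its \emph{cell}.

\smallskip\noindent\emph{Pieces.}
A bounded hole is a Jordan domain. For an unbounded hole $U$, a Riemann
map identifies $\overline U$ with the closed disk minus a closed subset
$Z$ of the circle. The Riemann map tends to $\infty$ at $Z$, so $Z$ is
nowhere dense. Vertices of both kinds accumulate at both ends of every
complementary arc of $Z$. We can therefore cut off an arbitrarily small
neighborhood of $Z$ by finitely many disjoint crosscuts, each joining
vertices of different kinds. We call these \emph{cuts}. What remains is
an arbitrarily large compact part of $\overline U$. We always leave at
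least four sides between two ends of cuts.

We define increasing compact sets $\Sigma_n$, each a finite union of
closed bounded holes and of such compact parts. Let $\Sigma_0$ have one
component in each $\overline{w(U_j)}$. Given $\Sigma_{n-1}$, choose a
smooth compactly supported function $u_n$ with
$$
\int_\C|\nabla u_n|^2\le1/n
$$
which equals $1$ on $\{|z|\le n\}$, on the cells meeting $\Sigma_{n-1}$
and on their neighbors. Then choose $\Sigma_n\supset\Sigma_{n-1}$, with
new cuts, so large that $u_n$ vanishes on the closure of the rest of the
holes, on the cells meeting this closure and on their neighbors. The
$\Sigma_n$ exhaust the closed holes. The closures of the components of
$\Sigma_n\setminus\Sigma_{n-1}$ are closed disks, the \emph{pieces of
generation} $n$, where $\Sigma_{-1}=\emptyset$.

The vertices of a piece which are not ends of cuts divide its boundary
into arcs. An arc is either a side, or a cut together with its two
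adjacent sides. In the second case the two sides carry the same letter,
because the cut joins vertices of different kinds. So the arcs carry
the letters $a$ and $b$ alternately.

In a piece of generation $n\ge1$, attach to each side the mean of $u_n$
over its cell. The two sides adjacent to a cut get the same number, $0$
or $1$. Draw chords according to Lemma~\ref{chord}. In a piece of
generation $0$, simply join the two ends of every $b$-arc. All cuts and
chords are taken smooth and transverse to the boundary.

\smallskip\noindent\emph{The map.}
The holes are now divided into polygons. A polygon is bounded
alternately by $\nu$ sides with the same letter and by $\nu$ cuts or
chords, and $\nu\le8$ in positive generations. Map each cut and each
chord diffeomorphically onto the crosscut, and keep $G$ on the sides.
The boundary of a polygon then covers the boundary of a half of some
$\Delta_j$ with degree $\nu$. Extend this to a quasiregular map of the
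polygon onto that half which is branched at most at one point, lying
over $a_j$ or $b_j$. This defines $G^\flat$, and (1) and (2) hold.

In a piece of generation $0$, all the $a$-sides belong to one polygon,
and this polygon is adjacent to a $b$-polygon with $\nu=1$. It has
$\nu\ge2$ unless $G$ is injective on the hole. So (3) follows from
Lemma~\ref{norm}(3).

\smallskip\noindent\emph{The type.}
Let $Y$ be the plane with the conformal structure pulled back by
$G^\flat$. For (4) we must show that $Y$ is parabolic. Give the cells,
and the polygons of positive generation, the metric pulled back by
$G^\flat$. They fall into finitely many isometry classes, so the
constants $C$ below are independent of $n$.

Along a boundary curve of a hole, let $u_{n,i}$ be the mean of $u_n$ on
the $i$-th cell. Let $\ell$ be the piecewise linear function with the
value $u_{n,i}$ at the midpoint of the $i$-th side, extended to the
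cells so as to be constant across the collar. The Poincar\'e inequality
on pairs of adjacent cells gives
$$
\sum|u_{n,i+1}-u_{n,i}|^2+
\int_{\rm cells}\big(|u_n-\ell|^2+|\nabla\ell|^2\big)\le C/n,
$$
where the sum runs over all the curves. Let $\eta$ be the pull-back of a
fixed cut-off function supported in the collars and equal to $1$ on
$\partial\Delta$. Outside the holes put $v_n=u_n+\eta(\ell-u_n)$. This
function has energy at most $C/n$ and boundary values $\ell$.

Extend $v_n$ by $1$ to the pieces of generation less than $n$, and by
$0$ to those of generation greater than $n$. Extend it linearly to the
chords of generation $n$. On the boundary of a polygon $X$ of generation
$n$, its Lipschitz constant is at most $C$ times the sum of
$\operatorname{osc}_Xu_n$ and the jumps $|u_{n,i+1}-u_{n,i}|$ at the
vertices of $X$. So it extends to $X$ with energy at most $C$ times the
square of this sum. By Lemma~\ref{chord}, the total energy of $v_n$ on
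$Y$ is at most $C/n$.

The functions $v_n$ have compact support and equal $1$ on $\Sigma_0$.
Hence $Y$ is parabolic and, being simply connected, is isomorphic to
$\C$.
\end{proof}

\section{No Levy curve implies a post-singularly finite realization}

Let $F_0$ be a topological entire map, and let $A\supset S(F_0)$ be a
finite forward invariant set. A \emph{Levy cycle} is a cyclically
indexed family of disjoint, pairwise non-isotopic, non-peripheral and
non-trivial simple closed curves $\gamma_i$ in $\C\setminus A$ such that
$\gamma_{i+1}$ has a closed lift of degree one isotopic to $\gamma_i$.

\begin{theorem}[{van Strien \cite[Theorem A and \S2]{vS}}]\label{vs}
If $(F_0,A)$ has no Levy cycle, then there are homeomorphisms
$\phi_0,\psi_0$, isotopic rel $A$, such that $\phi_0F_0\psi_0^{-1}$ is
entire. At the corresponding fixed point, the derivative of the
pull-back map on the Teichm\"uller space of $\C\setminus A$ has norm less
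than one.
\end{theorem}

Put $N=\#P^*+J+1$. We define $F_0=G^\flat wh$, where $h$ is a
homeomorphism compactly supported in $\bigcup U_j$, chosen as follows.

If $j$ is not fixed, let $wh$ carry $e_j$ onto the lift given by
Lemma~\ref{fill}(3), with $F_0(a_j)=a_{s(j)}$.

Let $j$ be fixed. That lift then starts at a critical point $c$, of
local degree $k\ge2$. Put $\theta=1/(k^N-1)$, and measure angles in
turns. Draw arcs $R_{j,1}=e_j,R_{j,2},\dots,R_{j,N}$ in $\Delta_j$,
disjoint except for their common initial point $a_j$, such that in a
local coordinate $R_{j,i}$ is the ray of angle $k^{i-1}\theta$. Choose a
coordinate at $c$ in which $G^\flat$ is $\zeta\mapsto\zeta^k$ and the
given lift has angle $k^{N-1}\theta$. The lifts at $c$ of angles
$\theta,\dots,k^{N-1}\theta$ form a star with the same cyclic order, and
we let $wh$ carry the first star onto the second, matching the two
coordinates. Then $F_0$ is $\zeta\mapsto\zeta^k$ near $a_j$ and permutes
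the arcs $R_{j,i}$ cyclically, each being mapped homeomorphically. Their
free ends, which we call \emph{tips}, are not critical.

Let $A$ consist of $S_0$ and the tips. It is forward invariant and
contains $S(F_0)$. Note that $F_0=F$ outside $F^{-1}(\Delta)$.

\begin{lemma}\label{levy}
If $f$ has no Levy curve, then $(F_0,A)$ has no Levy cycle.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the union of the curves of a Levy cycle, and $\Gamma'$
the union of their lifts of degree one. The disks bounded by $\Gamma'$
are mapped homeomorphically onto those bounded by $\Gamma$. So the
latter all contain the same number of points of $A$, and these points
are periodic and not critical. It follows that the disks are disjoint,
and that the marked points in them are tips or points of $P^*$.

Let $\mathcal R$ be the union of all the arcs $R_{j,i}$, and put
$\Gamma$ in minimal position with these arcs. We count intersections as
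in \cite{PT}:
$$
\#(\Gamma\cap\mathcal R)\le\#(\Gamma'\cap\mathcal R)\le
\#(\Gamma'\cap F_0^{-1}(\mathcal R))=\#(\Gamma\cap\mathcal R).
$$
Equality has two consequences. First, $F_0$ is injective on
$\Gamma'\cup\mathcal R$. Second, $\Gamma'$ is in minimal position too,
so a homeomorphism isotopic to the identity rel $A$ preserves every
$R_{j,i}$ and carries $\Gamma$ to $\Gamma'$ \cite[Lemma 2.9]{FM}.

Let $j$ be fixed. We claim that no Jordan curve in
$\Gamma\cup\mathcal R$ passes through $a_j$. Otherwise choose one whose
inside has the largest possible angle $\alpha$ at $a_j$. There is a
Jordan curve with the same angle in $\Gamma'\cup\mathcal R$. The map
$F_0$ is injective on it, hence on its inside. Its image is thus a
Jordan curve in $\Gamma\cup\mathcal R$ with angle $k\alpha>\alpha$. This
proves the claim.

Suppose that $\Gamma$ meets some $R_{j,i}$. Then so does $\Gamma'$, and
hence $\Gamma$ meets the next arc, and so all $N$ of them. By the claim,
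these arcs lie in distinct components $C_1,\dots,C_N$ of
$(\Gamma\cup\mathcal R)\setminus\{a_j\}$. Each $C_i$ contains a curve of
$\Gamma$. Either this curve surrounds a point of $P^*$, or it surrounds
two tips. In the second case both of their arcs cross the curve. They
cannot both start at $a_j$, so $C_i$ contains some $a_{j'}$ with
$j'\ne j$. Each point of $P^*$ and each $a_{j'}$ arises from at most one
$C_i$. Hence $N\le\#P^*+J-1$, a contradiction.

So $\Gamma$ misses $\mathcal R$ and surrounds only points of $P^*$. Then
$\Gamma'$ misses $\mathcal R$ and all the $e_j$, and so the cycle can be
isotoped off $\overline\Delta$. After this isotopy, its lifts under
$F_0$ are lifts under $F$ and also miss $\overline\Delta$. The incl usion
of $\C\setminus(\overline\Delta\cup P^*)$ into
$\C\setminus(P^*\cup\{a_1,\dots,a_J\})$ is a homotopy equivalence. So the
isotopies defining the cycle can be taken in
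$\C\setminus(\overline\Delta\cup P^*)\subset\C\setminus Q$, and we get a
Levy curve of $f$.
\end{proof}

By Theorem~\ref{vs}, we have $\phi_0F_0=g_0\psi_0$ with $g_0$ entire. We
take $\phi_0$ to be a quasiconformal diffeomorphism, and identify $A$
with $\phi_0(A)$. The tips are repelling, being non-critical cycles of a
post-singularly finite function.

\begin{lemma}\label{ray}
For each $j$ there is an arc $\rho_j$ from $a_j$ to $b_j$ in
$\C\setminus A$, homotopic to $\phi_0(e_j)$, with the following
properties. If $j$ is fixed, $\rho_j$ is an internal ray of period $N$
of the immediate basin of $a_j$. Otherwise $g_0(\rho_j)=\rho_{s(j)}$.
\end{lemma}

\begin{proof}
It suffices to treat a fixed $j$, since the other arcs are obtained by
lifting. A point other than $a_j$ in a B\"ottcher disk has an infinite
orbit, and so is not a singular value. Pulling back such disks shows
that $g_0$ is conjugate to $z^k$ on the whole immediate basin $B$.

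Take $z_0\in\phi_0(e_j)$ so near $a_j$ that the part of the arc before
$z_0$ lies in $B$, and let $\tau_0$ be the part after $z_0$. The branch
of $g_0^{-nN}$ fixing $b_j$ is univalent on a fixed simply connected
neighborhood of $\tau_0$. Let $z_n$ and $\tau_n$ be the images of $z_0$
and $\tau_0$ under it. By Koebe's theorem, $\tau_n$ shrinks to $b_j$.

The lift of $\phi_0(e_j)$ under $g_0^N$ which ends at $b_j$ is homotopic
to $\phi_0(e_j)$. So there is a path $\delta_0\subset B\setminus\{a_j\}$
from $z_0$ to $z_1$ with $\delta_0\tau_1\simeq\tau_0$. Its successive
lifts $\delta_n\subset B$ join $z_n$ to $z_{n+1}$, satisfy
$\delta_n\tau_{n+1}\simeq\tau_n$, and have bounded hyperbolic length. On
the half-plane covering $B\setminus\{a_j\}$, the map $g_0^N$ is an affine
expansion. The concatenation of the $\delta_n$ therefore stays within
bounded hyperbolic distance of an invariant internal ray $\rho_j$. As
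$z_n\to b_j\in\partial B$, this ray lands at $b_j$ and is homotopic to
$\phi_0(e_j)$.
\end{proof}

Let $T_j$ be the closure of the union of the $N$ rays in the orbit of
$\rho_j$ if $j$ is fixed, and the closure of $\rho_j$ otherwise. These
trees are pairwise disjoint. Indeed, their edges are distinct lifts of
the periodic rays, and their vertices are distinct points of $A$. Choose
disjoint Jordan neighborhoods $O_j$ of $T_j$ with
$\overline O_j\cap A=T_j\cap A$.

\section{From post-singularly finite to sub-hyperbolic}

We perturb $g_0$ twice. The first perturbation moves the singular values
$b_j$ into the basins. The second restores the original structure on the
distant parts of the holes.

Consider parameters $y=(x,t)\in\C^A\times\C^J$ near the point $y_0$
given by $x_p=p$ and $t=0$. We normalize by keeping $x_p=p$ at the two
points $a_{j_0},b_{j_0}$, for one fixed index $j_0$. Put
$$
\chi_y(z)=z+\sum_{p\in A}(x_p-p)\eta_p(z)+\sum_jt_j\eta_{b_j}(z).
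$$
Here $\eta_p$ is a bump function equal to $1$ near $p$, and the supports
are disjoint from each other and from the curves $\partial O_j$. Let
$\kappa_y$ be the quasiconformal map fixing $a_{j_0}$ and $b_{j_0}$ for
which $g_y=\chi_yg_0\kappa_y^{-1}$ is entire. Both $\kappa_y$ and $g_y$
depend holomorphically on $y$.

For fixed $j$, choose a small round disk $V_j$ centered at $b_j$ on which
the branch $\Lambda_j$ of $g_0^{-N}$ fixing $b_j$ is a contraction. We
require that $g_0^i(\Lambda_j(\overline V_j))\subset O_j$ for
$0\le i\le N$. We also require that, for each $j'\ne j$ with $s(j')=j$,
the inverse branch of $g_0$ at $b_{j'}$ maps $\overline V_j$ into
$O_{j'}$. These branches and properties persist for holomorphic maps $g$
close to $g_0$ on a large disk; we write $\Lambda_{j,g}$ for the
perturbed branch. Choose $z_j\in\rho_j$ such that the part of $\rho_j$
after $z_j$ lies in $V_j$.

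Given $n$, define $\Theta(y)=(x',t')$ as follows, with $g=g_y$.
\begin{itemize}
\item If $g_0(p)$ is not one of the $b_j$, then $x'_p=\kappa_y(p)$. If
$g_0(p)=b_j$, then $p$ is not critical, and $x'_p$ is the $g$-preimage
of $x_{b_j}$ near $p$.
\item For fixed $j$, let $\beta_j$ be the fixed point of $\Lambda_{j,g}$
and let $v_j=\Lambda_{j,g}^n(z_j)$. For the other $j$, let $\beta_j,v_j$
be the $g$-preimages of $\beta_{s(j)},v_{s(j)}$ near $b_j$. Put
$t'_j=v_j-\beta_j$.
\end{itemize}
The normalization is preserved, since $N\ge2$.

For $t=0$, the map $x\mapsto x'$ is the pull-back map of $(F_0,A)$ in
local coordinates. By Theorem~\ref{vs}, it maps every small closed ball
$X$, for a suitable norm, into its interior. The same then holds for
$|t|\le\varepsilon$ if $\varepsilon$ is small enough. Moreover $t'\to0$
uniformly as $n\to\infty$. Thus there are arbitrarily small
neighborhoods $K=X\times\{|t|\le\varepsilon\}$ of $y_0$ such that, for
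large $n$, the holomorphic map $\Theta$ sends $K$ into its interior. It
then has a unique fixed point $y^*=(x,t)$ in $K$. For $g=g_{y^*}$ we have
$g(x_p)=x_{g_0(p)}$ for all $p\in A$. Hence $x_{b_j}=\beta_j$, and
$\chi_{y^*}(b_j)=v_j$.

\begin{lemma}\label{disks}
If $K$ is small enough, there is a quasiconformal diffeomorphism
$\phi_1$, isotopic to $\phi_0$ rel $S_0$, such that the disks
$\widetilde\Delta_j=\chi_{y^*}\phi_1(\Delta_j)$ satisfy
$g_{y^*}(\widetilde\Delta_j)\Subset\widetilde\Delta_{s(j)}$.
\end{lemma}

\begin{proof}
Write $g=g_{y^*}$. For fixed $j$, the point $x_{a_j}$ is a critical
fixed point of $g$. Consider the open set of points whose orbits stay in
$\bigcup O_i$ and converge to one of these fixed points. Let
$W_j\subset O_j$ be its component containing $x_{a_j}$. Then
$g(W_j)\subset W_{s(j)}$, and $W_j$ is simply connected by the maximum
principle. Any given compact part of $T_j$ which avoids the tips and
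$b_j$ has a neighborhood contained in $W_j$ once $K$ is small.

Let $j$ be fixed. By the last remark, $z_j$ is joined to
$\Lambda_{j,g}(z_j)$ by a path in $W_j\cap V_j$. The successive images of
this path under $\Lambda_{j,g}$ lie in the same open set, by the choice
of $V_j$. So $v_j\in W_j$, whatever $n$ is. Pulling these paths back once
more gives $v_j\in W_j$ for the other $j$ too.

Let $\widetilde\Delta_j$ be the hyperbolic disk in $W_j$ centered at
$x_{a_j}$, of radius $R+1$ if $j$ is fixed and of radius $R$ otherwise.
Take $R$ so large that $v_j\in\widetilde\Delta_j$ for all $j$. The
Schwarz lemma gives the required inclusions.

The Jordan disks $\phi_0(\Delta_j)$ and $O_j$ both meet $S_0$ in
$\{a_j,b_j\}$, and by Lemma~\ref{ray} they contain homotopic arcs joining
these points. The disk $\chi_{y^*}^{-1}(\widetilde\Delta_j)$ lies in
$O_j$ and contains both points. So the boundaries of the three disks are
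homotopic in $\C\setminus S_0$. An ambient isotopy rel $S_0$ therefore
carries all the $\phi_0(\Delta_j)$ to the
$\chi_{y^*}^{-1}(\widetilde\Delta_j)$, and this defines $\phi_1$.
\end{proof}

\begin{lemma}\label{weak}
There are quasiconformal maps $\phi,\psi$, isotopic rel
$\overline\Delta\cup P^*$, such that $\phi F\psi^{-1}$ is holomorphic
outside $\psi(F^{-1}(\overline\Delta))$.
\end{lemma}

\begin{proof}
Put $A_*=P^*\cup\{a_1,\dots,a_J\}$. Lifting the isotopy from $\phi_0$ to
$\phi_1$, we get a homeomorphism $\Psi$ with $\phi_1G^\flat=g_0\Psi$ such
that $\Psi wh$ is isotopic to $\phi_1$ rel $A_*$. The map $\Psi$ is
locally quasiconformal, but its dilatation need not be bounded.

For $y\in K$ and $r>0$, define a Beltrami coefficient as follows. It is
that of $\chi_y\phi_1G^\flat$ outside the holes and on
$\Psi^{-1}\{|z|\le r\}$, and it is zero elsewhere. Its norm is less than
one, because $G^\flat$ is locally quasiregular and is holomorphic
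outside the closed holes. Let $\Psi_{y,r}$ be the quasiconformal map with
this coefficient, normalized so that $\kappa_{y,r}=\Psi_{y,r}\Psi^{-1}$
fixes $a_{j_0}$ and $b_{j_0}$. It depends continuously on $y$.

The map $\kappa_{y,r}\kappa_y^{-1}$ is univalent on $\kappa_y\{|z|<r\}$
and fixes two points. These domains exhaust the plane, which is where
parabolicity is used. Hence $\kappa_{y,r}\to\kappa_y$ locally uniformly
as $r\to\infty$, uniformly in $y\in K$. The map
$$
g_{y,r}=\chi_yg_0\kappa_{y,r}^{-1}=\chi_y\phi_1G^\flat\Psi_{y,r}^{-1}
$$
is holomorphic on $\kappa_{y,r}\{|z|<r\}$ and converges to $g_y$.

Define $\Theta_r$ in the same way as $\Theta$, using $\kappa_{y,r}$ and
$g_{y,r}$. Then $\Theta_r\to\Theta$ uniformly on $K$. By Brouwer's
theorem, $\Theta_r$ has a fixed point $y(r)$ for large $r$, and
$y(r)\to y^*$ since $y^*$ is unique. Fix a large $r$, put $y=y(r)$, and
let
$$
\phi=\chi_y\phi_1,\qquad \psi_1=\Psi_{y,r}w .
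$$
Both maps are quasiconformal, and they have the following properties.
\begin{enumerate}
\item $\phi F\psi_1^{-1}$ is holomorphic outside
$\psi_1(F^{-1}(\overline\Delta))$, because $G=G^\flat$ outside the holes.
\item $\psi_1h=\kappa_{y,r}\Psi wh$ is isotopic to $\phi$ rel $A_*$.
Indeed, $\kappa_{y,r}$ and $\chi_y$ agree on $A_*$ by the fixed point
equation, and both are close to the identity on a large disk if $K$ is
small and $r$ is large.
\item $\phi(\overline\Delta_j)\subset\psi_1(U_j)$. Indeed, for large $r$,
Lemma~\ref{disks} gives
$g_{y,r}(\phi(\overline\Delta_j))\subset\phi(\Delta_{s(j)})$, and
$\psi_1(U_j)$ is the component of $g_{y,r}^{-1}(\phi(\Delta_{s(j)}))$
containing $\psi_1h(a_j)=\phi(a_j)$.
\end{enumerate}

By (3), we can change $\psi_1$ on a compact subset of each $U_j$ to get
a quasiconformal map $\psi$ with $\psi=\phi$ on $\overline\Delta$. The
domain $U_j$ is simply connected and meets $A_*$ only in $a_j$. So $\psi$
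is isotopic to $\psi_1h$, and hence to $\phi$, rel $A_*$. It follows that
$\phi^{-1}\psi$ is isotopic rel $\overline\Delta\cup P^*$ to a product of
Dehn twists about the curves $\partial\Delta_j$ \cite[\S3.6]{FM}. We undo
these by twisting $\psi$ in the rings $U_j\setminus\overline\Delta_j$.
None of these changes affects (1).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Necessity and uniqueness are Lemmas~\ref{nec} and~\ref{contr}. If $f$
has no Levy curve, apply Lemma~\ref{surg} to the maps of
Lemma~\ref{weak}, with $O=D$ and $E=\overline\Delta$. Since
$Q\subset\overline\Delta\cup P^*$, this realizes $f^m$. By
Lemma~\ref{contr}, $f$ is realized.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Add disjoint disks so that $D_j$ belongs to a cyclically ordered family
of $p_j$ disks. Over each disk choose a component of its $G$-preimage.
Over $D_j$, which contains a singular value, choose one on which $G$ is
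not injective. Let $w$ be a quasiconformal map which is affine near each
closed disk and sends it into the component chosen over the next disk.
Then $f=Gw$ is a model with $P=\emptyset$.

A Levy curve would surround one of the disks, say $D'$. For arbitrarily
large $l$, the map $f^l$ would then be injective on the inside of a lift
of this curve. That inside contains the component of $f^{-l}(D)$ through
$D'$, and on this component $f^l$ is not injective once $l$ exceeds the
periods. So $f$ is realized, by quasiconformal maps. There are no other
attracting cycles, since each one attracts a singular value.
\end{proof}

\section{Baker domains}

For Theorem~\ref{baker} we use the polynomial case of the theorem of
Cui, Jiang and Sullivan, in the following form. Let $p$ be a
quasiregular branched covering of $\C$ which equals $z^d$ near $\infty$,
with $d\ge2$, and whose critical orbits are finite or escape. Let $Z$ be
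the union of its post-critical set and finitely many finite orbits. If
$(p,Z)$ has no Levy cycle, then there are quasiconformal maps
$\phi,\psi$, isotopic rel $Z$ and a neighborhood of $\infty$, such that
$\phi p\psi^{-1}$ is a polynomial. This combines \cite{CT,ZJ} with the
reduction of obstructions to Levy cycles in \cite{BFH}; see
\cite[Theorem 3.4]{GZ} and \cite[\S3]{HXY}.

Let $f$ be a Baker model without Levy curves, and put
$\Omega=\C\setminus H$. Call the components of $f^{-1}(L)$
\emph{sheets}. They lie in $\Omega$ by (B1). Let $\mathcal E$ be a finite
union of at least two sheets, including all those which have degree
greater than one, meet $P$, or meet the compact set off which
$\chi^{-1}f$ is holomorphic.

\begin{lemma}\label{pl}
There are quasiconformal maps $\phi,\psi$, isotopic rel $H\cup P$, which
are equal and conformal outside a compact subset of $\mathcal E$, and
such that $\phi f\psi^{-1}$ is holomorphic on
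$\psi(\mathcal E\cap f^{-1}(\Omega))$.
\end{lemma}

\begin{proof}
Let $V=\Omega\cap\{|z|<R\}$ and $V'=\mathcal E\cap f^{-1}(V)$. By (B3),
for large $R$ the set $V'$ is a finite union of quasidisks with disjoint
closures contained in $V$, each mapped properly onto $V$. We may also
assume that $P\subset V$ and, by (B4), that $f$ is holomorphic on
$(\mathcal E\cap f^{-1}(\Omega))\setminus\overline{V'}$.

As in the straightening of generalized polynomial-like maps \cite{LM},
extend $f|V'$ to a quasiregular branched covering $p$ of $\C$ such that
$p^{-1}(V)=V'$, $p=z^d$ near $\infty$, and $p^n\to\infty$ uniformly
outside $V'$. Let $Z$ consist of the post-critical set of $p$ and the
points of $P$ whose $f$-orbits stay in $P$. The other points of $P$
escape under $p$.

A curve of a Levy cycle of $(p,Z)$ surrounds only periodic marked
points, and these lie in $P$. After sufficiently many lifts, the curves
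and the isotopies of such a cycle lie in $V'$ and avoid the escaping
points of $P$. They would give a Levy curve of $f$. So the theorem above
applies. Lifting its isotopy finitely many times, we obtain $\phi,\psi$
isotopic rel $P\cup(\C\setminus V')$ such that $g=\phi p\psi^{-1}$ is a
polynomial.

Transport the standard structure of $\C\setminus V'$ by $\phi$, and pull
it back by the iterates of $g|\phi(V')$. Use the standard structure at
the points which never leave $\phi(V')$. This structure has bounded
dilatation. Compose $\phi$ and $\psi$ with a map which integrates it.
They become conformal outside $\overline{V'}$, while $\phi f\psi^{-1}$
remains holomorphic on $\psi(V')$. On the rest of
$\mathcal E\cap f^{-1}(\Omega)$, the map $f$ is holomorphic and takes
values outside $V$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{baker}]
Necessity is Lemma~\ref{nec}. For sufficiency, take $\phi,\psi$ from
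Lemma~\ref{pl}. It remains to correct the sheets outside $\mathcal E$.

Let $\alpha$ and $\beta$ be quasiconformal self-maps of $\Omega$ fixing
$\infty$, with the Beltrami coefficients of $\phi$ and $\chi^{-1}$
respectively. These coefficients have bounded support, so by reflection
we may normalize both maps to be $z+O(1/z)$ at $\infty$. Put
$\omega=\alpha^{-1}\beta$. Then $\phi\omega\chi$ is conformal on
$\chi^{-1}(\Omega)$. The boundary values of $\omega$ are quasisymmetric
and at bounded distance from the identity. Hence $\omega$ extends to a
quasiconformal map of $\C$ which is the identity on $\{\re z\ge1/2\}$,
and it is isotopic to the identity relative to this set.

On each sheet outside $\mathcal E$, where $f$ is injective, put
$\vartheta=f^{-1}\omega f$. Let $\vartheta$ be the identity elsewhere.
The sheets form a locally finite family, so $\vartheta$ is a
quasiconformal homeomorphism, and it is isotopic to the identity rel
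$H\cup P$. On these sheets,
$$
\phi f\vartheta\psi^{-1}=(\phi\omega\chi)(\chi^{-1}f)\psi^{-1}
$$
is holomorphic over $\phi(\Omega)$. Together with Lemma~\ref{pl}, this
shows that the pair $\phi,\ \psi\vartheta^{-1}$ satisfies the hypotheses
of Lemma~\ref{surg}, with $E=H$ and $O$ the interior of $H$. So $f$ is
realized. By (B1), the iterates of the realization tend to $\infty$ on a
neighborhood of the connected forward invariant image of $H$, which
therefore lies in a Baker domain.
\end{proof}

\end{document}
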